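\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\bC}{\overline{\mathbb C}}
\newcommand{\D}{\mathbb D}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{On invariant fields of directions and instability of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a critical point in the Julia set makes a rational map $R$ unstable, with no summability hypothesis. More generally, if $\chi$ is a unitary character of $\C^*$ which is non-trivial on the circle and $|\lambda|=1$, then the equation $u(R)\chi(R')=\lambda u$ has non-zero measurable solutions on the Julia set only for Latt\`es maps.
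\end{abstract}
\maketitle

\section{Motivation and main results}

Let $R$ be a rational map of degree $d\geq2$ with Julia set $J(R)$. The Fatou conjecture predicts that hyperbolic maps are dense in the space $Rat_d$. Since structurally stable maps are dense \cite{MSS}, it amounts to the following assertion.

\smallskip
\textit{A map with a critical point in its Julia set is never structurally stable.}
\smallskip

One approach looks at the spectrum $\sigma_n(c)=1/(R^n)'(R(c))$ of a critical point $c\in J(R)$. Avila \cite{Av}, Levin \cite{Le1,Le2} and Makienko \cite{Ma} obtained instability when the spectrum is absolutely summable, under conditions on the postcritical set (see also Astorg \cite{As}). Cabrera, Makienko and Poirier allowed divergent series.

\begin{theorem}[\cite{CMP}]\label{th.old}
Let $c\in J(R)$ be a critical point with bounded orbit such that $\{|\sigma_n(c)|\}$ is N\"orlund regular. Suppose that the Cauchy transform of some Voronoi measure of $c$ does not vanish identically off the support of that measure. Then $R$ is unstable.
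\end{theorem}

Later, Cabrera and Makienko \cite{CM} replaced the condition on the Cauchy transform by a dissipativity condition, but a non-zero measure is still required. We remove all these hypotheses.

A stable non-hyperbolic map would carry an invariant line field on its Julia set. We exclude a larger class of objects. Fix
$$\chi(a)=\left(\frac{a}{|a|}\right)^k|a|^{is},\qquad k\in\mathbb Z\setminus\{0\},\quad s\in\mathbb R,$$
and put $\phi^*u=(u\circ\phi)\,\chi(\phi')$ for non-constant meromorphic $\phi$. Line fields correspond to $k=-2$ and $s=0$. Other values of $k$ give unit vector fields, tripod fields, cross fields and so on.

\begin{theorem}\label{th.main}
Let $u$ be a measurable function with $|u|=1$ on a subset of $J(R)$ of positive area and $u=0$ elsewhere. Suppose that $R^*u=\lambda u$ almost everywhere, where $|\lambda|=1$. Then $R$ is a Latt\`es map.

More precisely, $R(\Theta(z))=\Theta(az+b)$, where $\Theta:\C\to\bC$ is the quotient by a discrete group $G$ of isometries. The function $\Theta^*u$ is constant, $\lambda=\chi(a)$, and the order of every rotation in $G$ divides $k$.
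\end{theorem}

Conversely, all such data produce a solution $u$.

\begin{corollary}\label{cor.fatou}
Only flexible Latt\`es maps carry an invariant line field on the Julia set. Hyperbolic maps are dense in $Rat_d$, and no map with a critical point in its Julia set is $J$-stable in $Rat_d$.
\end{corollary}

The next statement concerns the Ruelle operator $R_*\phi(z)=\sum_{R(y)=z}\phi(y)/R'(y)^2$ and the action of $R$ on unit tangent vectors, which are studied in \cite{CMP,CM}.

\begin{corollary}\label{cor.abel}
Suppose that $R$ is not a Latt\`es map, and let $|\lambda|=1$.
\begin{enumerate}
\item For every $\phi\in L_1(J(R))$, the Abel averages $(1-r)\sum_n(r\lambda)^nR_*^n\phi$ tend to $0$ in $L_1(J(R))$ as $r\uparrow1$.
\item A bounded measurable function $\Phi$ on $J(R)\times S^1$ with $\Phi(R(z),vR'(z)/|R'(z)|)=\lambda\Phi(z,v)$ is almost everywhere independent of $v$.
\end{enumerate}
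\end{corollary}

Absence of invariant line fields was known for many classes of maps; see \cite{Mc,GP} and the references there. Recently Ye, Chen and Zhao \cite{YCZ} have proposed a proof for all rational maps other than flexible Latt\`es maps. That is the case $(k,s,\lambda)=(-2,0,1)$ of Theorem \ref{th.main}, and it implies Corollary \ref{cor.fatou}, so we claim no priority for this case. We know their preprint only through \cite{GP} and use nothing from it. To our knowledge the theorem is new for general $k$, $s$ and $\lambda$. Such fields define no quasiconformal deformation, and our proof uses none.

\medskip
\textbf{The method.} We magnify $u$ near a point where it is almost constant. If the magnified discs reach a definite size with bounded degree, then $R$ is a Latt\`es map. This is the classical conical argument (McMullen \cite{Mc}, Martin and Mayer \cite{MM}). The difficulty is that many critical points may erode the discs gradually. Against this we use that $R^T$ has only $O(T)$ critical values, which must be shared among $T$ successive images of a disc. The count fails when those images pile up, which happens when an iterate is close to the identity. This \textit{neutral case} is excluded first.

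Several ideas are borrowed. Lemma \ref{lem.count} is a variant of a counting lemma of Benjamini and Schramm \cite{BS}. The hyperbolic area of a punctured sphere serves as a finite budget, as in Ye's proof of Sullivan's theorem \cite{Ye}. Lemma \ref{lem.field} uses a Wiman--Valiron rescaling. The neutral case imitates the continued fraction renormalization of Yoccoz \cite{Yo}. The last step uses Przytycki's observation \cite{Pr} that too close a return to a critical point creates an attracting cycle.

\section{Preliminary results}

Let $u$ be as in Theorem \ref{th.main}. Passing to $\bar u$ if necessary, we assume $k\geq1$. The level sets of $\chi$ have empty interior, so a conformal germ $\gamma$ with $\chi(\gamma')$ constant is affine.

\begin{lemma}\label{lem.lattes}
Theorem \ref{th.main} holds if $u$ agrees almost everywhere on some open set with a continuous unimodular function.
\end{lemma}

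\begin{proof}
In this case $J(R)=\bC$. Take a repelling periodic point in the open set, with period $p$, multiplier $\rho$ and linearizer $\Theta:\C\to\bC$. The map $\Theta$ is onto. The function $v=\Theta^*u$ satisfies $v(\rho z)\chi(\rho)=\lambda^pv(z)$ and is continuous and non-zero at $0$. Hence $v(\rho z)=v(z)$, and $v$ is constant.

So every conformal germ with $\Theta\circ\gamma=\Theta$ is affine with $\chi(\gamma')=1$, and every germ with $\Theta\circ\gamma=R\circ\Theta$ is affine with $\chi(\gamma')=\lambda$. The germs of the first kind form a group $G$. Since $\Theta$ is not constant, $G$ is a discrete group of isometries, and $\Theta$ identifies $\C/G$ with $\bC$.
\end{proof}

\textit{From now on we assume that there is no such open set, and we seek a contradiction.}

\medskip
\textbf{Conventions.} Points, times and coordinates will depend on an index, which we suppress. To avoid extracting subsequences, we take limits along a fixed non-principal ultrafilter, and assertions are meant for a set of indices in that ultrafilter. The diagonal argument is available as usual. Maps converge locally uniformly. Valence is counted with multiplicity. If $l\leq n$, the valence of $R^l$ on a set is at most that of $R^n$.

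A \textit{frame} is a parametrization $z\mapsto a+\rho z$ or $z\mapsto1/(a+\rho z)$ of the sphere, with $a$ bounded and $\rho\to0$. We write points, maps and $u$ in the coordinate of the frame, but $\diam$ and $\dist$ are spherical. A frame is \textit{flat} on a domain $U\subset\C$ if $u$ tends to a unimodular constant in $L^1_{loc}(U)$. Then every disc in $U$ meets $J(R)$, so the iterates of $R$ are not all univalent on it.

We often use the following \textit{filling principle}. Let $D$ be a disc with $\diam D\to0$. If $\max_{l\leq n}\diam R^l(\partial D)\to0$, then $\max_{l\leq n}\diam R^l(D)\to0$. Indeed, if $R^{l-1}(D)$ is small, then $R^l(D)$ lies in a hemisphere, and the maximum principle bounds its diameter by a fixed multiple of $\diam R^l(\partial D)$.

\begin{lemma}\label{lem.limit}
Consider a frame which is flat on $U$.
\begin{enumerate}
\item Let $R^n$ have locally bounded valence on $U$. Then $\max_{l\leq n}\diam R^l(K)\to0$ for compact $K\subset U$. In a suitable target frame, $R^n$ converges on $U$ to a non-constant holomorphic function.
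\item Suppose that, in a common target frame, $R^{n_1}$ and $R^{n_2}$ converge on two discs in $U$ to non-constant functions $h_1$ and $h_2$. Then every conformal germ with $h_1\circ\gamma=h_2$ is affine, and $\chi(\gamma')=1$ if $n_1=n_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Z$ be a cycle of $R$ with at least three points. The sets $R^{-n}(Z)$ have a discrete limit in $U$. Away from it, $R^l$ omits $Z$ for any choice of $l\leq n$, and so converges to a map $\phi$ into the sphere. If $\phi$ were not constant, then $\phi^*u$ would be a unimodular constant, against our standing assumption. The filling principle now gives the first assertion.

Choose the target frame so that the image of a fixed disc compactly contained in $U$ has diameter $1$ and contains $0$. The maps $R^n$ have no poles on compact sets and omit $0$ and $1$ away from a discrete set. They converge by Montel's theorem and the maximum principle.

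(2) In the target frame, $u$ converges in $L^1$ near a regular value of $h_j$ to a continuous unimodular function $v$ for which $h_j^*v$ is constant. The two constants agree if $n_1=n_2$. Their ratio is $\chi(\gamma')$.
\end{proof}

Call a non-constant holomorphic function $h$ \textit{flat} if every conformal germ with $h\circ\gamma=h$ is affine with $\chi(\gamma')=1$. The limits in Lemma \ref{lem.limit} are flat.

\begin{lemma}\label{lem.flat}
Let $h$ be flat.
\begin{enumerate}
\item Every local degree of $h$ divides $k$.
\item If $h$ is entire and has valence greater than $k$, then
\begin{equation}\label{eq.trig}
h(z)=w_0+\alpha e^{2\pi iz/\beta}+\tilde\alpha e^{-2\pi iz/\beta},\qquad\alpha\neq0.\tag{*}
\end{equation}
\item For each integer $l\geq1$ there is $M(l)$ with the following property. If $h$ is defined on $B(0,2l)$ and has valence at most $k$ on $\D$, then it has valence at most $M(l)$ on $B(0,3l/2)$.
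\end{enumerate}
\end{lemma}

\begin{proof}
(1) At a point of local degree $e$ there is a germ $\gamma$ with $\gamma'=\exp(2\pi i/e)$.

(2) The germs form a discrete group $G$ of isometries, and $h$ induces an injection $\C/G\to\C$. The group is infinite by (1), and it is not cocompact. So it is generated by a translation and possibly a half turn.

(3) Suppose that a regular fibre has $k+1$ points in $B(0,3l/2)$ within $\epsilon$ of one another. A germ $\gamma$ joining two of them satisfies $h\circ\gamma=h$ on the convex set $B(0,2l)\cap\gamma^{-1}B(0,2l)$. If $\gamma$ has a fixed point there, then $(\gamma')^k=1$. Otherwise $|\gamma'-1|\leq2\epsilon/l$. The numbers $\gamma'$ are ratios of values of $h'$ at the $k+1$ points. So for small $\epsilon$ the second alternative holds for some pair. This $\gamma$ moves the points of $\D$ by at most $6\epsilon$. Then $0,\gamma(0),\dots,\gamma^k(0)$ are distinct points of $\D$ in one fibre, which is impossible.
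\end{proof}

\begin{lemma}\label{lem.cover}
Let rational maps $F$ have a non-constant limit on a disc, and let $X\subset\bC$ be a domain with countable complement which contains no limit point of their critical values. Then $F$ converges, on a domain $\Omega$ meeting that disc, to a covering $h:\Omega\to X$.
\end{lemma}

\begin{proof}
The inverse branches of $F$ are univalent on discs compactly contained in $X$. Univalent maps which have a non-constant limit on part of a disc converge on the whole disc. So a limit of inverse branches continues to a locally injective map $g$ on the universal covering $\pi:\tilde X\to X$. Take $\Omega=g(\tilde X)$ and $h\circ g=\pi$.
\end{proof}

\section{Some estimates on critical values}

The results of this section are applied through the fact that $R^n$ has at most $(2d-2)n$ critical values.

\begin{lemma}\label{lem.count}
Given a finite set $P\subset\bC$ and $N\geq1$, there are at most $\#P/N$ pairs $(z_j,\sigma_j)$ with the following property. Suppose $\dist(w,w')=t>0$ and each of $w,w'$ has at least $N$ points of $P$ within $t/100$. Then $\dist(z_j,w)\leq2t$ and $t/4\leq\sigma_j\leq2t$ for some $j$.
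\end{lemma}

\begin{proof}
We may assume $N\leq\#P$. About each point of $P$ take the smallest closed disc containing $N$ points of $P$. Go through these discs by increasing radius, keeping those which are disjoint from the ones already kept. The set $Z$ of their centres has at most $\#P/N$ points, and it comes within $t/20$ of both $w$ and $w'$.

Enumerate $Z$ so that $z_j$ is a point farthest from $\{z_1,\dots,z_{j-1}\}$. Let $\sigma_j$ be that distance, with $\sigma_1=\infty$. The points with $\sigma_j\geq t/4$ are $t/4$-dense in $Z$. Two of them lie within $3t/10$ of $w$ and $w'$ respectively, and the later of the two is as required.
\end{proof}

\begin{proposition}\label{prop.spread}
Consider a frame which is flat on $U$. Let $m\leq n$ and $T\geq1$ satisfy $n-m=O(T)$. Suppose that $R^m$ has locally bounded valence on $U$, and that $R^{n+T}$ is univalent on a disc $U'\subset U$. Then one of the following holds.
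\begin{enumerate}
\item $R^n$ has locally bounded valence on $U$.
\item There are $a<a'$ in $[n,n+T]$, with $a'-a=o(T)$, such that $R^a$ and $R^{a'}$ have the same univalent limit on $U'$ in a common target frame.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (2) fails.

\textit{Choice of a time.} For $a\in[n,n+T]$ let $w_a$ be the image under $R^a$ of the centre of $U'$, and let $s_a=\diam R^a(\frac12U')$. Fix $K$. For any pair $(z,\sigma)$, the number of $a$ with $\dist(w_a,z)\leq K\sigma$ and $1/K\leq s_a/\sigma\leq K$ is bounded uniformly. Indeed, the corresponding univalent maps lie in a compact family, so otherwise the pigeonhole principle gives (2).

Let $P$ be the set of critical values of $R^{n+T-m}$, so $\#P=O(T)$. Call $a$ \textit{$(K,N)$-crowded} if there are points $w,w'$ as in Lemma \ref{lem.count}, within $Ks_a$ of $w_a$ and with $t\geq s_a/K$. By that lemma at most $C(K)T/N$ times are $(K,N)$-crowded. Choose $N_K\geq2^{K+1}C(K)$. By the diagonal argument there is $a$ which is not $(K,N_K)$-crowded for any integer $K\geq1$.

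In a target frame of size $s_a$ at $w_a$, the limit set of $P$ has at most one accumulation point in $\C$. Together with $\infty$ it forms a countable compact set $\Lambda$. Put $X=\bC\setminus\Lambda$. We show that in this frame $R^a$, which converges on $U'$, converges on all of $U$. This implies (1).

\textit{Reduction.} Let $h_0$ be the limit of $R^m$. Let $U_0\Subset U$ be a disc near whose closure $h_0$ is univalent, and on part of which $R^a$ has a non-constant limit. Put $V=h_0(U_0)$ and $\phi=h_0^{-1}:V\to U_0$. Lemma \ref{lem.cover}, applied to $R^{a-m}$, gives a covering $h:\Omega\to X$ with $\Omega\cap V\neq\emptyset$.

It suffices to prove that $V\setminus\Omega$ is polar. In that case almost every circle about the centre of $U_0$ avoids $\phi(V\setminus\Omega)$. By Lemma \ref{lem.limit}, the filling principle and the maximum principle, $R^a$ converges on all of $U_0$. So convergence spreads over $U$ minus the critical points of $h_0$, and these are filled in the same way.

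Suppose then that $V\setminus\Omega$ is not polar. In particular, $\Omega$ is hyperbolic.

\textit{First case: all cluster values of $h$ at points of $V\cap\partial\Omega$ lie in $\Lambda$.} Take a function $v\not\equiv-\infty$ which is subharmonic off one point of $X$ and equals $-\infty$ on $\Lambda$. Then $v\circ h$, extended by $-\infty$, is subharmonic near each point of $V\cap\partial\Omega$. So the complement of $\Omega$ is polar near each such point. As $V$ is connected, $V\setminus\Omega$ is polar, a contradiction.

\textit{Second case: some cluster value at $z_*\in V\cap\partial\Omega$ lies in $X$.} Let $\pi:\tilde X\to X$ be the universal covering. Since $\Omega$ is hyperbolic, there are lifts $g_j:\tilde X\to\Omega$ of $\pi$ which tend to $z_*$ locally uniformly as $j\to\infty$. On a given compact connected set the maps $\phi\circ g_j$ are defined for large $j$, and by Lemma \ref{lem.limit}(2) they are affine images of one another. Hence a germ of one of them continues to a locally injective holomorphic map $G:\tilde X\to\C$, which on each compact set is an affine image of $\phi\circ g_j$ for large $j$.

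It follows that $G(t_1)=G(t_2)$ implies $\pi(t_1)=\pi(t_2)$. So $\pi=H\circ G$ for a covering $H:\Omega'\to X$, where $\Omega'=G(\tilde X)$. Again by Lemma \ref{lem.limit}(2), the deck transformations of $\pi$ change $G$ by affine maps. Thus $X=\Omega'/\Gamma$ for a discrete affine group $\Gamma$.

Such a group acts discontinuously on $\C$ or on $\C$ minus a point, and the quotient is a compact surface with finitely many punctures. The subdomain $X$ of this surface has no Green function, so its complement is polar. Therefore $\C\setminus\Omega'$ is polar.

Finally, $h=H\circ\phi$ near some point. A path in $\phi^{-1}(\Omega')$ starting there is sent by $H\circ\phi$ to a path in $X$. By analytic continuation it is the lift of that path under $h$, so it lies in $\Omega$. Hence $V\setminus\Omega\subset\phi^{-1}(\C\setminus\Omega')$ is polar, a contradiction.
\end{proof}

We write $Sf$ for the Schwarzian derivative of $f$.

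\begin{lemma}\label{lem.cell}
For every $L>0$ there are $\eta,C>0$ with the following property. Let $f$ be a rational map and $Z=f(Z)$ a finite set with at least three points. Let $V_0$ consist of $Z$ and the critical values of $f$. Put $V=V_0\cup f(V_0)$, and let $\omega$ be the hyperbolic area of $\bC\setminus V$. If $|f(z)-z-1|\leq\eta$ on $\D$ and $\omega(\D)\leq\eta$, then $f$ is univalent on $B(0,L)$ and $|Sf|\leq C\omega(\D)$ there.
\end{lemma}

\begin{proof}
Take counterexamples with $\eta\to0$ and $C\to\infty$. We begin with a remark. Suppose that, in some M\"obius coordinate, $f$ has a non-constant limit on a disc and $V$ has at most two limit points. Let $X$ be the complement of the limit set of $V_0$, and let $h:\Omega\to X$ be given by Lemma \ref{lem.cover}. No limit point of $V_0$ lies in $\Omega$: use $f(Z)=Z$ if there is one such point, and $f(V_0)\subset V$ if there are two. As $\Omega$ covers $X$, this forces $\Omega=X$. So the limit of $f$ is a self-covering of $X$.

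Since $\omega(\D)\to0$, the set $V$ has at most two limit points. Since $f\to z+1$, the remark shows that $V_0\to\infty$. After a conjugacy tending to the identity we may assume $\infty\in Z$. Let $v$ be a point of $V_0$ nearest to $0$ and put $\delta=|v|$. The inverse branch $g$ of $f$ with $g\to z-1$ is holomorphic and univalent on $B(0,\delta)$. So $f$ is univalent on bounded sets, and $Sg=O(\delta^{-2})$ there. Let $\rho$ be the hyperbolic density. If $\delta\rho$ is bounded below on $\frac12\D$, we have a contradiction.

Otherwise, in the coordinate $\zeta=(z-v)/\delta$ the only limit points of $V$ are $0$ and $\infty$. By the remark, the limit of $f$ has the form $c\zeta^e$. It has a fixed point of multiplier $1$ on the unit circle, so it is the identity. Let $\{\theta<|\zeta|<1/\theta\}$ be the largest annulus of this form which misses $V_0$. Then $\theta\to0$, and $g$ is single valued and univalent on the annulus.

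Compose $g$ with a M\"obius map to get $\psi$, which omits $0$ and $\infty$ and has winding number $1$. By Koebe's theorem $\zeta\psi'/\psi$ is bounded on $2\theta\leq|\zeta|\leq1/(2\theta)$. Its Laurent series has constant term $1$, so it equals $1+O(\theta)$ on $1/2\leq|\zeta|\leq2$. Thus $Sg=O(\theta\delta^{-2})$ on bounded sets of the $z$-plane. On the other hand, comparison with a thrice punctured sphere gives $\rho\geq c/(\delta\log(1/\theta))$ on $\D$. So $Sg=O(\omega(\D))$, a contradiction.
\end{proof}

\begin{lemma}\label{lem.field}
Consider a frame which is flat on $\D$ and in which $f=R^p\to id$ on $\D$. Suppose that there is no $0<t<p$ with $R^t\to id$ on $\D$. Put $\xi(z)=f(z)-z$. Then $\xi/\max_{|z|\leq1/2}|\xi|$ converges on $\D$ to a non-zero polynomial of degree at most $1$.
\end{lemma}

\begin{proof}
Suppose first that the normalized $\xi$ is locally bounded. For small times, the flow of the limit vector field is a limit of iterates of $f$. So the flow is affine by Lemma \ref{lem.limit}(2), and we are done.

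Otherwise the convex function $\varphi(t)=\log\max_{|z|=e^t}|\xi|$ has right derivative $\varphi'(t_0)\to\infty$ for some fixed $t_0<0$. The variation of $1/\varphi'$ on $[t_0,t_0/2]$ tends to $0$. By the Hardy--Littlewood inequality there is $t_*$ in the middle third of this interval with
$$|1/\varphi'(t)-1/\varphi'(t_*)|\leq o(1)|t-t_*|.$$
With $N=\varphi'(t_*)$ we get $\varphi(t_*+t/N)-\varphi(t_*)\to t$. Let $|\xi|$ attain its maximum over $|z|=e^{t_*}$ at $z_*$. Then $\xi(z_*(1+\zeta/N))/\xi(z_*)$ tends to an entire function which is bounded by $|e^\zeta|$ and equals $1$ at $0$, that is, to $e^\zeta$. After a bounded imaginary shift of $\zeta$, the map $f$ reads
$$\zeta\mapsto\zeta+\epsilon(e^\zeta+o(1)),\qquad\epsilon>0.$$
Here $\epsilon\to0$ because $\xi'(z_*)\to0$. Put $n=\lfloor1/\epsilon\rfloor$. The iterates $f^{\lfloor\theta n\rfloor}$ approximate the flow $e^{-\zeta}\mapsto e^{-\zeta}-\theta$. So a branch of $f^{-n}$ tends to $-\log(e^{-\zeta}+1)$, which is singular at each point $(2j+1)\pi i$. Therefore, for each integer $j$, the map $f^n$ has a critical value $w_j\to(2j+1)\pi i$.

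Fix $K$. By the pigeonhole principle there are $j\neq j'$ with $w_{j'}=R^{lp+t}(w_j)$, where $0\leq l\leq n/K$ and $0\leq t<p$. Put $w=f^l(w_j)$ and $\theta=\lim l/n$. Then $\im w\to(2j+1)\pi$, so $t\neq0$. The map $R^t$ is univalent on compact subsets of $\D$, commutes with $f$ and sends $w$ to $w_{j'}$. Hence
$$(R^t)'(w)=(1+o(1))\,\xi(w_{j'})/\xi(w)\to1+\theta.$$
In the original frame $w$ and $w_{j'}$ both tend to $\lim z_*$. By Lemma \ref{lem.limit}, $R^t$ tends to the affine map which fixes this point with multiplier $1+\theta$. Since $\theta\leq1/K$, the diagonal argument gives $0<t<p$ with $R^t\to id$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}

\subsection{The neutral case}

The purpose of this subsection is to exclude the second alternative of Proposition \ref{prop.spread}.

\begin{proposition}\label{prop.neutral}
There is no frame in which, on some disc, $u$ converges in $L^1$ to a continuous unimodular function and $R^p\to id$ with $p\geq1$.
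\end{proposition}

In Lemmas \ref{lem.overlap}--\ref{lem.short} we assume
\begin{equation}\label{eq.T}
\textit{the frame is flat on $\C$, and $f=R^p\to z+1$ on $\C$.}\tag{T}
\end{equation}
Call $t\geq0$ a \textit{return with step} $b$ if $R^t\to z+b$ on $\C$. Sums and non-negative differences of returns are returns. If $t$ is a return and $l\leq t$, then $R^l$ is univalent on compact sets, so its limit is affine. We denote by $(N_T)$ the condition that no return $1\leq t=o(T)$ has step $0$.

Fix $L\geq20$ so that every holomorphic univalent $\phi$ on $B(0,L/2)$ satisfies $|\phi'/\phi'(0)-1|<1/10$ on $B(0,10)$.

\begin{lemma}\label{lem.overlap}
Let the points $z$ and $z'$ be bounded.
\begin{enumerate}
\item If $R^t$ is univalent on $B(z',L)$ and $R^t(z')=z$, then $R^t$ tends to a translation on this disc, and on any larger domain where it has locally bounded valence.
\item Let $n\leq n'$, and let $R^n$ and $R^{n'}$ be univalent on $B(z,L)$ and $B(z',L)$ respectively. If $R^n(z)=R^{n'}(z')$, then $R^{n'-n}(z')=z$.
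\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $R^t(f(z'))=f(z)$, the given frame serves as the target frame in Lemma \ref{lem.limit}. The limit is affine and commutes with $z+1$.

(2) Put $w=R^n(z)$ and $\delta=\dist(w,f(w))$. Let $g\to z-1$ be the local inverse of $f$. By Lemma \ref{lem.limit}(1) and the choice of $L$, the set $R^n(B(z,5))$ contains the disc of radius $2\delta$ about $w$. As $f\circ R^n=R^n\circ f$, the map $f$ is injective on that disc. The points $R^n(g(z))$ and $R^{n'}(g(z'))$ both lie in it and are sent to $w$, so they coincide.

If $n\geq p$, this says $R^{n-p}(z)=R^{n'-p}(z')$, and we repeat the argument. If $n<p$, we apply $R^{p-n}$ and obtain the claim.
\end{proof}

\begin{lemma}\label{lem.extend}
Let $q\geq1$ be a return with step $b$, and assume $(N_T)$ for $T=\max(p,q)$. Let $U$ be a convex domain containing $U-1$ and $U-b$, and put $\hat U=\bigcup_{j,j'\geq0}(U+j+j'b)$. Suppose that $R^n$ is univalent on $B(z,2L)$ for each $z\in U$. Then $R^n$ is univalent on every compact subset of $\hat U$ at distance greater than $2$ from $\partial\hat U$.
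\end{lemma}

\begin{proof}
Fix $j,j'$ and put $t=jp+j'q$. The map $R^{n+t+T}=R^n\circ R^{t+T}$ is univalent on a disc of radius $2L-1$ centred in $U$. Apply Proposition \ref{prop.spread} to the times $n$ and $n+t$, with $U'$ a small concentric disc. In the second alternative, Hurwitz's theorem and Lemma \ref{lem.overlap} make $a'-a$ a return with step $0$, against $(N_T)$. So $R^{n+t}$ has locally bounded valence on $U$.

It follows that $R^n$ has locally bounded valence on the convex domain $\hat U$. Let $h$ be its limit. By Lemma \ref{lem.overlap}(2), $h$ is injective on $U$.

Suppose that $h(z)=h(z')$ for distinct regular points at distance greater than $2$ from $\partial\hat U$. Exchanging them if necessary, we have $h\circ\gamma=h$ on $B(z,2)$, where $\gamma(\zeta)=z'+a(\zeta-z)$ and $|a|\leq1$. Since $f$ commutes with $R^n$, for $\zeta$ near $z$ we get
$$h(\gamma(\zeta)+1)=h(\zeta+1)=h(\gamma(\zeta)+a).$$
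Put $\beta=a-1$ if $a\neq1$, and $\beta=z'-z$ if $a=1$. Then $h(\zeta+\beta)=h(\zeta)$ on the non-empty convex set $\hat U\cap(\hat U-\beta)$. This set meets $U\cap(U-\beta)$, which contradicts injectivity on $U$.
\end{proof}

\begin{lemma}\label{lem.real}
If $(N_T)$ holds and $p=O(T)$, then every return $q=O(T)$ has real step.
\end{lemma}

\begin{proof}
Suppose that the step $b$ is not real. Let $n$ be the last time at which $R^n$ is univalent on $B=B(0,2L+3+|b|)$. Write $R^n=R^{n-t}\circ R^t$ with $t=jp+j'q$. This shows that Lemma \ref{lem.extend} applies to the open cone spanned by $-1$ and $-b$. Here $\hat U=\C$. So $R^{n+p}=R^n\circ f$ is univalent on $B$, a contradiction.
\end{proof}

\begin{lemma}\label{lem.short}
There is a return $q\geq1$ whose step has modulus at most $1/2$.
\end{lemma}

\begin{proof}
Suppose not. Then $(N_T)$ holds for every $T$. For real $y$, say that the \textit{row} $y$ is \textit{alive} at time $n$ if $R^n$ is univalent on $B(iy,3L)$. In that case call $R^n(B(iy,2))$ a \textit{cell} of the row. Every bounded row eventually dies. Let $\omega$ be the measure of Lemma \ref{lem.cell} for $f$ and a fixed cycle $Z$ of $R$. By the Gauss--Bonnet formula its total mass is at most $C_0p$.

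\textit{There is $\epsilon>0$ such that the measures of the cells of any bounded row add up to at least $\epsilon p$.} Otherwise, for some $l_0<p$, the cells with times $l\equiv l_0\pmod p$ have total measure less than $\epsilon$. We have $SR^{l_0}\to0$. Take $\eta$ and $C$ from Lemma \ref{lem.cell} for the radius $4L$. Suppose that the row is alive at such a time $l$, and that $|SR^l|\leq\eta'$ on $B(iy,3L)$ for a small constant $\eta'$. In a suitable M\"obius coordinate on the target, $R^l$ is then $C^1$-close to $z-iy$, and $f$ is $\eta$-close to $z+1$ on $\D$. If $\epsilon\leq\eta$, that lemma shows that the row is alive at time $l+p$, and
$$|SR^{l+p}-SR^l|\leq4C\,\omega\big(R^l(B(iy,2))\big)\quad\text{on }B(iy,3L).$$
If also $\epsilon\leq\eta'/(8C)$, the induction never stops, which is absurd.

\textit{Many nearby rows die at the edge of a wide strip.} Fix an integer $N\geq6C_0/\epsilon$ and then a large $H$. For $1\leq j\leq2N$ put $H_j=H-5Lj$. Let $t_j$ be the last time at which all rows $|y|\leq H_j$ are alive, and let $y_j$ be one of them which is dead at time $t_j+1$. Apply Lemma \ref{lem.extend} with $q=p$ to the half strip $\{\re z<0,\ |\im z|<H_j\}$. It shows that $R^{t_j}$, and hence $R^{t_j+p}$, is univalent on compact subsets of $\{|\im z|<H_j-2\}$. So $H_j-4L<|y_j|\leq H_j$.

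\textit{Their cells overlap.} Take $N$ of the rows $y_j$ with the same sign. Their cells have total measure at least $6C_0p$, so six of the cells have a common point. Let $l$ be the least of their times. One of the other five, with time $l+q$, either belongs to a different row or has $q\notin\{0,p,\dots,4p\}$.

By Lemma \ref{lem.overlap}, $R^q\to z+b$ on the strip $|\im z|<H-10LN-2$, where $|b|\leq10LN+4$. Moreover, either $|\im b|\geq1$, or else $|b|\leq4$ and $q\notin\{0,p,\dots,4p\}$. Letting $H\to\infty$ diagonally, we obtain a return $q$ with the same alternative. By Lemma \ref{lem.real} its step $b$ is real. If $j$ is an integer nearest to $b$, then $|q-jp|\geq1$ is a return with step $\pm(b-j)$, a contradiction.
\end{proof}

Next we set up a continued fraction algorithm in the original coordinate. Let $x\in\D$ be a non-periodic point and put $b(t)=R^t(x)-x$. Given constants $M,W,\delta$, call a pair of integers $1\leq p<q$ \textit{admissible at} $x$ if the following hold with $B=B(x,W|b(p)|)$.
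\begin{enumerate}
\item[(a)] $B$ has radius at most $\delta$, and for some $|u_0|=1$ the mean of $|u-u_0|$ is at most $\delta$ on every disc in $B$ centred at $x$.
\item[(b)] $|R^p(z)-z-b(p)|\leq|b(p)|/W$ on $B$, the map $R^q$ is univalent on the concentric disc $0.9B$, and $|b(q)|\leq0.6|b(p)|$.
\item[(c)] If $0<t<q$ and $|b(t)|\leq10|b(p)|$, then $t\equiv lp\pmod q$ with $|l|\leq M$.
\end{enumerate}
Below, negative powers denote the inverse branches which are close to translations.

\begin{lemma}\label{lem.step}
For every $M\geq30$ there are $W\geq10M$ and $\delta>0$ such that every admissible pair has the following properties.
\begin{enumerate}
\item $|R^q(z)-z-b(q)|\leq|b(q)|/W$ on $0.8B$.
\item Put $N=|b(p)/b(q)|$. There is an integer $|m|\leq3N$ such that $q'=|p+mq|\leq3Nq$, the pair $(q,q')$ is admissible, and $R^{q'}=((R^q)^m\circ R^p)^{\pm1}$ on $0.55B$.
\end{enumerate}
\end{lemma}

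\begin{proof}
(1) We fix any $W\geq10M$ and let $\delta\to0$. Use the frame in which $x=0$ and $b(p)=1$. By Lemma \ref{lem.limit}, $R^p$ tends to $\tau(z)=z+1+\beta z$ with $|\beta|\leq W^{-2}$. The points $R^q(0)$ and $R^q(1)=R^p(R^q(0))$ have distinct finite limits. So $R^q$ tends to an affine map commuting with $\tau$, that is, to $z+\alpha(1+\beta z)$ with $\alpha=\lim b(q)$. If $\alpha\neq0$ we get
$$(R^q(z)-z)/b(q)\to1+\beta z,$$
which proves (1).

Let $\alpha=0$. If $R^t\to id$ with $0<t<q$, then (c) gives $t=lp+l'q$ with $|l|\leq M$ and $l'$ bounded. So $\tau^l=id$ and $l=0$, which is impossible. Thus Lemma \ref{lem.field} applies on $0.9B$. The affine vector field it provides is invariant under $\tau$, so it is a multiple of $1+\beta z$. The displayed limit holds again.

(2) Now let $W\to\infty$, with $\delta\to0$ so fast that (1) holds. Use the frame in which $x=0$ and $b(q)=1$. Then \eqref{eq.T} holds for $f=R^q$. On $0.7B$, Cauchy's estimate gives $|f'-1|\leq10/(W^2N)$ and $|(R^p)'-1|\leq10/W^2$. Note that $N\geq5/3$.

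Choose $|m|\leq1.1N+1$ so that $\gamma=f^m\circ R^p$ satisfies $|\re\gamma(0)|\leq0.55$. Then $0<q'\leq3Nq$. Also $\gamma'\to1$ uniformly on $0.6B$, and $R^{q'}=\gamma^{\pm1}$ is univalent on $0.55B$. Put $b'=b(q')=\pm\gamma(0)(1+o(1))$.

We claim that if $0<t\leq3Nq$ and $|b(t)|\leq10$, then
\begin{equation}\label{eq.lattice}
t=lq'+l'q,\quad|l|\leq M,\quad b(t)=lb'(1+o(1))+l'(1+o(1)).\tag{**}
\end{equation}
Write $t=t'+jq$ with $0\leq t'<q$. The map $R^{t'}$ is univalent on $0.9B$ and sends $f^j(0)$ to $b(t)$. By Lemma \ref{lem.overlap}(1), applied in the frame where $b(p)=1$, we have $|b(t')|\leq10+3N+o(N)\leq10N$. So (c) gives $t=lq'+l'q$ with $|l|\leq M$ and $l'=O(N)$. All the powers involved are univalent on discs of radius $O(N)$ about $0$. Hence $b(t)=f^{l'}((R^{q'})^l(0))$, and the claim follows.

Suppose that $|b'|\leq0.6$. Since $N\geq5/3$, we have $|m|\geq2$, and so $q'>q$. By \eqref{eq.lattice}, $|l'|\leq(10+0.6M)(1+o(1))\leq M$. Thus $(q,q')$ satisfies (c), and it is admissible.

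It remains to exclude $|b'|>0.6$. If $b'$ is bounded, its limit is not real. Then \eqref{eq.lattice} gives $(N_{3Nq})$, and Lemma \ref{lem.real} is contradicted. So $b'\to\infty$, with argument tending to $\pm\pi/2$. We now use that two cycles on the sphere have intersection number zero.

Let $t\geq1$ be least with $|b(t)|\leq0.6$. By Lemmas \ref{lem.short} and \ref{lem.overlap}, $t$ exists and is a return. By \eqref{eq.lattice}, $t>3Nq$. Condition $(N_t)$ holds, so all returns up to $t$ have real steps. Let $a=0.8\mp3i$, with sign opposite to that of $\im b'$. The chains
\begin{align*}
\Gamma&=\sum_{0\leq n<q}R^n[b(t),1]+\sum_{q\leq n<t}R^n[0,1],\\
\Gamma'&=\sum_{0\leq n<q}R^n[a,R^{q'}(a)]-\sum_{0\leq n<q'}R^n[a,f(a)]
\end{align*}
are cycles, since their boundaries telescope. The second sum in $\Gamma'$ misses $\Gamma$. Otherwise Lemma \ref{lem.overlap} would give a return less than $t$ whose step has imaginary part $\pm3$.

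Each $R^n$ appearing here is univalent, with small image, on arbitrarily large discs about the points of its segment. By Koebe's theorem it is asymptotically affine at unit scale, and it commutes with $f$. At a point $w$ of an arc, measure angles from the direction pointing from $w$ to $f(w)$. The arcs of $\Gamma$ have angle $o(1)$. The arcs of the first sum in $\Gamma'$ have angle $\arg b'+o(1)$. So all crossings have the same sign. There is at least one, because $[a,R^{q'}(a)]$ crosses $[b(t),1]$ near $0.8$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.neutral}]
Suppose that there is such a frame. After a conjugacy, it shrinks to the point $0$.

\textit{The first pair.} By the Hardy--Littlewood inequality we can choose a non-periodic point $x$, well inside the disc, such that every infinitely smaller frame centred at $x$ is flat on $\C$. In the frame where $x=0$ and $b(p)=1$ we have \eqref{eq.T}. Replace $p$ by the least $t\geq1$ with $|b(t)|\leq|b(p)|$, and rescale again. By Lemma \ref{lem.overlap}(1), condition \eqref{eq.T} persists.

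Let $T\geq1$ be least with $|b(T)|\leq0.6$. By Lemmas \ref{lem.short} and \ref{lem.overlap}, $T$ is a return. Also $T>p$, and $(N_T)$ holds. The returns $t=O(T)$ and their negatives form a group. Send each of them to $(\lim t/T,\text{ step of }t)$. By Lemma \ref{lem.real} and the minimality of $T$, this embeds the group as a discrete subgroup of $\mathbb R^2$. The images of $p$ and $T$ are independent, and $p$ is primitive by its minimality. Complete $p$ to a basis by a return $q\geq1$ whose step has modulus at most $1/2$. Then $q>p$. By Lemmas \ref{lem.overlap} and \ref{lem.real},
\begin{equation}\label{eq.height}
|\im(R^n(z)-z)|<1\quad\text{whenever }n\leq2q\text{ and }z,R^n(z)\in B(0,400).\tag{***}
\end{equation}

Only finitely many returns less than $q$ have step of modulus at most $10$. So there is $M\geq30$ for which (c) holds at every bounded base point. Take $W$ and $\delta$ from Lemma \ref{lem.step}. By the Hardy--Littlewood inequality there are non-periodic points $x^\pm\to\pm100i$ at which $(p,q)$ is admissible. From now on we fix one index for which all of this holds, with the errors $o(1)$ sufficiently small.

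\textit{Two barriers.} Let $x$ now denote either of $x^\pm$. Lemma \ref{lem.step} gives admissible pairs $(p_j,p_{j+1})$ for all $j\geq0$, with $p_0=p$ and $p_1=q$. Put $\tau_j=R^{p_j}$, $b_j=b(p_j)$ and $N_j=\lfloor3|b_{j-1}/b_j|\rfloor$. Fix $J$ and consider the points
$$\tau_1^{l_1}\circ\dots\circ\tau_{J+1}^{l_{J+1}}(z),\qquad|z-x|\leq|b_J|,\quad|l_j|\leq3N_j.$$
By Lemma \ref{lem.step}(1), the factor $\tau_j^{l_j}$ moves its argument by at most $10|b_{j-1}|$ and keeps it in $B(x,26|b_{j-1}|)$. So all these points lie in $B(x,27)$.

We define paths $\sigma_j$ from $x$ to $\tau_j(x)$ by descending induction. Let $\sigma_{J+1}$ and $\sigma_J$ be segments. We have $\tau_j(x)=\tau_{j+1}^{-m}\tau_{j+2}^{\pm1}(x)$ with $|m|\leq N_{j+1}$. To form $\sigma_j$, join $x$ to $\tau_{j+1}^{-m}(x)$ by paths $\tau_{j+1}^l(\sigma_{j+1})$. Then continue along $\tau_{j+1}^{-m}(\sigma_{j+2})$, or backwards along $\tau_{j+1}^{-m}\tau_{j+2}^{-1}(\sigma_{j+2})$.

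The points of $\sigma_0$ have the form above with $|l_j|\leq N_j$. Let $\sigma$ be the image of $\sigma_0$ under $\tau_1^{N_1}\circ\dots\circ\tau_{J+1}^{N_{J+1}}$. It joins a point to its image under $f$. Since forward iterates commute, its points have the form above with $0\leq l_j\leq2N_j$. Every $n<p_{J+2}$ can be written as $n'+\sum_{j=1}^{J+1}l_jp_j$ with $0\leq n'<q$ and $0\leq l_j\leq N_j$. So we have paths $\sigma^\pm\subset B(x^\pm,27)$ with
$$R^n(\sigma^\pm)\subset\bigcup_{n'<q}R^{n'}(B(x^\pm,27))\qquad\text{for all }n<p_{J+2}.$$

\textit{The region between them.} Glue the segment $[-200i,200i]$ to its image by $f$. The region between the two becomes an annulus, on which the height $\im z$ is defined up to a small error. The map $R^q$ induces an injective holomorphic map $\gamma$ on the part with heights between $-170$ and $170$. One step of $\gamma$ is realized by one of $R^{q-p}$, $R^q$, $R^{q+p}$, chosen to keep $|\re z|\leq30$.

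The paths $\sigma^\pm$ project to homologous essential loops. By the last inclusion and \eqref{eq.height}, the loops $\gamma^m(\sigma^\pm)$ have heights within $30$ of $\pm100$ as long as $2mq<p_{J+2}$. The cycle $\sigma^--\sigma^+$ bounds in the annulus and has index $1$ about each $z\in\D$. The map $\gamma$ preserves such indices. By induction, $\gamma^m(z)$ has height between $-131$ and $131$ for the same $m$. Since $J$ is arbitrary, this holds for all $m$.

Thus the orbit of every $z\in\D$ returns to $\{|\re z|\leq30,\ |\im z|\leq132\}$ with gaps at most $2q$. By \eqref{eq.height} it never enters $B(300i,1)$. By Montel's theorem $\D$ lies in the Fatou set. But $\D$ meets $J(R)$.
\end{proof}

\subsection{The general case}

Let $x\in\C$ be a Lebesgue point of $u$ with $|u(x)|=1$ whose orbit $x_n=R^n(x)$ contains no critical point. Let $r_n$ be the largest $r\leq1$ such that $R^n$ has valence at most $k$ on $B(x,r)$. Since $x\in J(R)$, the numbers $r_n$ decrease to $0$. All frames centred at $x$ are flat on $\C$. By Lemma \ref{lem.limit},
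$$s_n=\diam R^n(B(x,r_n/2))\to0.$$
By \textit{frame $n$} we mean the frame of size $s_n$ at $x_n$.

The map $R^{n+1}$ has valence at most $kd$ on $B(x,r_n)$, and its limits have local degree at most $k$. So there is $K_0\geq1$ with $r_{n+1}\geq r_n/K_0$ for all $n$. Call $n$ \textit{$K$-good} if $R^n$ has valence at most $M(l)$ on $B(x,lr_n)$ for $l=1,\dots,K$.

\begin{lemma}\label{lem.good}
For all $K,K_1,C$ there is $N$ with the following property. If $T\geq1$, $N\leq m\leq n\leq m+CT$, $r_m\geq2Kr_n$ and $r_{n+T}\geq r_n/K_1$, then $n$ is $K$-good.
\end{lemma}

\begin{proof}
Let $N\to\infty$ and use the frame $x+r_nz$, with $U=B(0,2K)$. By Lemma \ref{lem.limit}, $R^{n+T}$ is univalent on some disc $U'\subset U$. In the second alternative of Proposition \ref{prop.spread}, $R^{a'-a}\to id$ on a disc of the target frame, against Proposition \ref{prop.neutral}. So $R^n$ has a flat limit on $U$, and Lemma \ref{lem.flat}(3) applies.
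\end{proof}

By compactness there is $D$ such that every function \eqref{eq.trig} with $2/k\leq|\beta|\leq2$ satisfies $2|h(0)-w_0|\leq D\sup_{|z|<1/2}|h(z)-h(0)|$. Call $n$ a \textit{fold at} a critical point $c$ if $\dist(x_n,c)\leq Ds_n$. Put $A=(2kK_0)^{2d-1}$. A \textit{double fold} is a pair $n<n'$ of folds at the same critical point with $r_{n'}\geq r_n/A$.

\begin{lemma}\label{lem.fold}
There is $K$ such that the following hold whenever $K\leq n<n'$ and all times in $[n,n']$ are $K$-good.
\begin{enumerate}
\item If $[n,n')$ contains no fold, then $r_n\leq2kr_{n'}$.
\item If $[n,n')$ contains at least $2k$ folds, then $r_n\geq2r_{n'}$.
\item If $n'=n+2p$, the pair $(n,n+p)$ is a double fold and $r_{n'}\geq r_{n+p}/A$, then $(n+p,n')$ is a double fold.
\end{enumerate}
\end{lemma}

\begin{proof}
Take counterexamples with $K\to\infty$. In each case we may assume that $r_n/r_{n'}$ is bounded; in (1) we decrease $n'$ to achieve this.

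For $l\in[n,n'+1]$, the map $R^l(x+r_lz)$ converges in frame $l$ to a flat entire function $h_l$. It has valence at most $k$ on $\D$ but on no larger concentric disc. So it has the form \eqref{eq.trig}, with a period $\beta_l$. Among any $k+1$ points of a regular fibre, two differ by a multiple of $\beta_l$, because $\tilde\alpha=0$ when $k=1$. Hence $2/k\leq|\beta_l|\leq2$.

Let $l\leq l'$ be two such times. The image of $h_l$ contains all large circles. By the filling principle and the maximum principle, $R^{l'-l}$ converges, from frame $l$ to frame $l'$, to an entire function $\Phi_{l,l'}$. It satisfies $\Phi_{l,l'}(h_l(z))=h_{l'}(\rho z)$, where $\rho=\lim r_l/r_{l'}$. Comparing growth, $\Phi_{l,l'}$ is a polynomial of degree $\rho|\beta_l/\beta_{l'}|$, so
$$\rho/k\leq\deg\Phi_{l,l'}\leq k\rho.$$

\textit{If $l\leq n'$ and a critical point $c$ is bounded in frame $l$, then $l$ is a fold at $c$.} Indeed, let $w$ be the limit of $c$ and $e\geq2$ its local degree. Then $(h_l-w)^e$ is again of the form \eqref{eq.trig}. So the coefficient $e\alpha^{e-1}(w_0-w)$ of its $(e-1)$-th Fourier mode vanishes. Thus $w=w_0$, and the choice of $D$ applies.

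(1) If $r_n>2kr_{n'}$, then $\Phi_{n,n'}$ has a critical point. So $R^{n'-n}$ has a critical point which is bounded in frame $n$. For some $l\in[n,n')$ its image under $R^{l-n}$ is a critical point of $R$, bounded in frame $l$. Then $l$ is a fold.

(2) For a fold $l$ we have $\deg\Phi_{l,l+1}\geq2$. So $\deg\Phi_{n,n'}\geq2^{2k}>2k$, and $\lim r_n/r_{n'}>2$.

(3) Let $c$ be the critical point of the double fold. If $s_{n+p}/s_n\to0$, then $R^p$ maps the disc of radius $2Ds_n$ about $c$ into itself. This is impossible, since that disc contains $x_n\in J(R)$. So $s_n=O(s_{n+p})$. As $\Phi_{n,n+p}$ is onto, there is $w$ bounded in frame $n$ with $R^p(w)=c$. The point $w$ is also bounded in frame $n+p$. Hence $c=R^p(w)$ is bounded in frame $n+2p$, and $n+2p$ is a fold at $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.main}]
Fix $K$ from Lemma \ref{lem.fold}, and say \textit{good} for $K$-good. Suppose that $n\geq K$, that all times in $[n,n']$ are good, and that $r_{n'}<r_n/A$. By Part (1) of that lemma, $[n,n')$ contains $2d-1$ folds $l$ with $r_l\geq r_n/A$. So it contains a double fold. Together with Part (3), this gives the following rule.

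\smallskip
\textit{If $(n,n+p)$ is a double fold, $n\geq K$ and all times in $[n,n+2p]$ are good, then $[n+p,n+2p]$ contains a double fold.}
\smallskip

Put $J=2k\lceil\log_2(2K)\rceil$, $C=2J+3$, $K_2=4KK_0A$ and $K_1=K_0K_2$. Take $N\geq K$ from Lemma \ref{lem.good}. Let $T$ be the least positive integer such that $r_{m_0+T}\leq r_{m_0}/K_2$ for some $m_0\geq N$, and fix such an $m_0$. By minimality,
$$r_{n+T}\geq r_n/K_1\qquad\text{for all }n\geq N.$$
Let $n_*$ be the first time with $r_{n_*}\leq r_{m_0}/(2K)$. By Lemma \ref{lem.good}, all times in $[n_*,m_0+CT]$ are good. Since $r_{m_0+T}<r_{n_*}/A$, the interval $[n_*,m_0+T]$ contains a double fold $(n_0,n_0+p_0)$.

We construct double folds $(n_j,n_j+p_j)$ such that all times in $[n_*,n_j+p_j]$ are good and the next double fold lies in $[n_j+p_j,n_j+2p_j]$. In particular $p_{j+1}\leq p_j\leq T$. By the rule, it is enough to check that every $n\in[n_j+p_j,n_j+2p_j]$ is good. If $j\leq J$, then $n\leq m_0+CT$. If $j>J$, put $m=n_{j-J}$. The interval $[m,n_j)$ contains at least $J$ folds, so $r_m\geq2Kr_n$ by Lemma \ref{lem.fold}(2). Also $n\leq m+CT$. So $n$ is good by Lemma \ref{lem.good}.

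The construction therefore never stops. Infinitely many of the double folds have the same gap $p$ and the same critical point $c$. Along them $x_{n_j}\to c$ and $x_{n_j+p}\to c$, because $s_n\to0$. So $R^p(c)=c$, and the orbit of $x$ accumulates at a superattracting cycle. This contradicts $x\in J(R)$. Our standing assumption is thus false, and Lemma \ref{lem.lattes} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.fatou}]
Take $\chi(a)=\bar a/a$ and $\lambda=1$. The rotations in $G$ have order $2$. The number $a$ is real and preserves a lattice, so it is an integer. Thus $R$ is a flexible Latt\`es map.

McMullen and Sullivan \cite{McS} proved that this statement implies the density of hyperbolic maps in $Rat_d$. Hyperbolic maps form an open and closed subset of the $J$-stable maps \cite[Chapter 4]{Mc}. So every $J$-stable map is hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.abel}]
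If $v$ is a non-zero measurable solution of $R^*v=\lambda v$ on $J(R)$, then $v/|v|$, extended by $0$, contradicts Theorem \ref{th.main}.

(1) The dual of the contraction $\lambda R_*$ therefore has no non-zero fixed point. So the range of $I-\lambda R_*$ is dense in $L_1(J(R))$. The Abel averages are contractions and tend to $0$ on this range.

(2) For $k\neq0$, the $k$-th Fourier coefficient of $\Phi$ solves the equation with $\chi(a)=(a/|a|)^k$. So it vanishes.
\end{proof}

Two questions are left open. The hypothesis $k\neq0$ bounds the local degrees in Lemma \ref{lem.flat}, and we have not treated the characters $|a|^{is}$. Also, Corollary \ref{cor.fatou} concerns the whole space $Rat_d$. It does not decide instability within the one-parameter families $R+\lambda$ considered in \cite{CMP}.

\end{document}
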